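# The acyclic edge colouring conjecture holds asymptotically

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fiamčík (1978) and Alon, Sudakov and Zaks (2001) conjectured that every graph of maximum degree $\Delta$ has a proper edge colouring with $\Delta+2$ colours and no two-coloured cycle. The best known bound for general graphs is about $3.142\Delta$. We prove that $\Delta+O(\Delta/\log\Delta)$ colours suffice.

## 1. Introduction

All graphs are finite and simple. A proper edge colouring is *acyclic* if no cycle uses only two colours. The least number of colours in such a colouring of $G$ is the *acyclic chromatic index* $a'(G)$. Clearly $a'(G)\ge\Delta$, where $\Delta$ is the maximum degree. The Acyclic Edge Colouring Conjecture of Fiamčík [8] and of Alon, Sudakov and Zaks [2] states that $a'(G)\le\Delta+2$.

The previous bounds for general graphs have the form $C\Delta+O(1)$:

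| $C$ | Authors |
|---|---|
| 64 | Alon, McDiarmid and Reed [1] |
| 16 | Molloy and Reed [14] |
| 9.62 | Ndreca, Procacci and Scoppola [16] |
| 4 | Esperet and Parreau [6] |
| 3.74 | Giotis, Kirousis, Psaromiligkos and Thilikos [9] |
| 3.569 | Fialho, de Lima and Procacci [7] |
| 3.142 | Kirousis, Livieratos and Singh [13] (2026) |

More is known for locally sparse graphs. Bernshteyn [3] obtained $(3+o(1))\Delta$ when a fixed bipartite subgraph is excluded. Cai, Perarnau, Reed and Watts [4] obtained $(1+\varepsilon)\Delta$ when both $\Delta$ and the girth are large in terms of $\varepsilon$. The conjecture itself holds when the girth is at least a large constant times $\Delta\log\Delta$ [2].

A 2008 preprint (arXiv:0803.1455) announced a bound of $\Delta+o(\Delta)$. I have not been able to consult its argument, and the later literature, including [4, 13], gives the bounds above as the best known.

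We prove the asymptotic form of the conjecture for all graphs.

**Theorem 1.** *There is $\Delta_0$ such that every graph $G$ of maximum degree $\Delta\ge\Delta_0$ satisfies*
$$a'(G)\le \Delta+17000\,\frac{\Delta}{\ln\Delta}.$$

The leading constant $1$ is optimal. The exact bound $\Delta+2$ remains open.

**Method.** We start from the semi-random scheme of Iliopoulos [11] for colouring hypergraphs of girth five. Its key idea is to control, for all $k$ simultaneously, the number of constraints that are $k$ choices away from being violated, while every available choice survives a round with the same probability.

We apply this idea to the constraints "do not close a two-coloured cycle". These have unbounded size and overlap heavily. So neither [11] nor the theorems on matchings that avoid conflicts of bounded size [5, 10] apply directly. Three observations replace the girth assumption.

1. If we build one colour class at a time, every second step of a two-coloured path is forced. This gives deterministic bounds on the overlaps of constraints.
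2. The new class can be sampled so that it contains any $s$ given edges with probability at most $2p^s$, for polylogarithmic $s$. Here $p$ is slightly less than the reciprocal of the uncoloured degree, so long two-coloured paths are rare.
3. A joint probability bound of this kind supplies, through high moments, all the concentration needed to construct the class.

We also use equalizing coin flips (see [15]), batches of independent random matchings in the spirit of Pippenger and Spencer [17], and a moment argument like that of Janson, Oleszkiewicz and Ruciński [12]. Condition (P3) below is analogous to the common 2-degree condition of Delcourt and Postle [5].

The only external theorem needed is the Lovász Local Lemma (see [15]). Consider finitely many events determined by independent variables, and write $B'\sim B$ if two distinct events share a variable. If there are $w_B\in[0,1)$ with
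$$\Pr[B]\le w_B\prod_{B'\sim B}(1-w_{B'})\quad\text{for all }B,$$
then with positive probability no event occurs. In particular, the conclusion holds if each event has probability at most $P$ and shares variables with at most $K$ others, where $eP(K+1)\le1$.

## 2. Partial colourings and counting

Throughout, $\Delta$ is sufficiently large and
$$\ell=\ln\Delta,\quad L=\lceil\ell^2\rceil,\quad r=\lceil\ell^4\rceil,\quad T=\lceil\Delta^{1/20}\rceil,\quad m=\lceil\Delta^{1/2}\rceil .$$
We write $\tilde O(X)$ for a quantity at most $\ell^CX$, where $C$ is an absolute constant. Edges are two-element sets of vertices, and $V(S)$ is the set of vertices covered by an edge set $S$. We use $0^0=1$.

A *partial colouring* is a sequence $M_1,\dots,M_q$ of pairwise edge-disjoint matchings such that the union of any two contains no cycle. Let $F$ be the set of uncoloured edges.

For a matching $M$, an *$M$-cycle* is a cycle whose edges lie alternately in $M$ and in $F\setminus M$. The latter are its *free* edges. A *short cycle* is an $M_j$-cycle, for some $j\le q$, with at most $L$ free edges.

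Write $M(u)$ for the partner of $u$ in $M$, and put $M(uv)=\{M(u),M(v)\}$ when both partners exist. This pair need not be an edge. An equality between such expressions includes the assertion that they are defined.

A partial colouring is **$(d,R,c)$-bounded** if the following hold.

- **(P1)** $F$ has maximum degree at most $d$.
- **(P2)** For each $x\in F$ and $1\le k<L$, at most $Rd^{k-1}$ short cycles contain $x$ and exactly $k$ other free edges.
- **(P3)** For distinct $x,y\in F$, at most $c$ ordered pairs $(i,j)$ satisfy $M_i(x)=M_j(y)$.

Until the end of Section 4, fix a $(d,R,c)$-bounded partial colouring with
$$q\le2\Delta,\qquad \Delta/\ell^2\le d\le\Delta,\qquad d\le R\le d\sqrt\ell,\qquad c\le\Delta^{4/5}.\tag{1}$$
Put
$$\Lambda=2000R/\ell,\qquad p=\frac1{d+2\Lambda}.$$
Then
$$2\Lambda\le d,\qquad \frac1{2d}\le p\le\frac1d,\qquad 1-pd=2\Lambda p\ge\frac{2000}{\ell}.\tag{2}$$

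### Contracting a matching

Let $M,W$ be edge-disjoint matchings and let $a\notin V(W)$. The component of $a$ in $M\cup W$ is a path starting at $a$. If its other end $b$ lies outside $V(W)\cup\{a\}$, put $M^W(a)=b$. Then also $M^W(b)=a$. Define $M^W(uv)=\{M^W(u),M^W(v)\}$.

If $M_j^W(a)=b$, then the $M_j$-edge at $a$ ends in $V(W)\cup\{b\}$. Hence, for a matching $W\subseteq F$ and given vertices $a,b$,
$$\#\{j:M_j^W(a)=b\}\le 2|W|+1.\tag{3}$$

The next lemma uses only (P1).

**Lemma 2.** *Let $M$ and $W\subseteq F\setminus M$ be matchings, let $x\in F$ be disjoint from $V(W)$, and let $k\ge1$. There are at most $d^{k-1}$ $M$-cycles whose free edges are $x$, some edges of $W$, and exactly $k$ further edges disjoint from $V(W)$.*

*Proof.* Let $x=uv$ and traverse the cycle from $u$, starting with its $M$-edge. The route is forced until $M^W(u)$, where the first further edge begins. It is likewise forced between consecutive further edges. Each of the first $k-1$ further edges has at most $d$ choices, and the last must end at $M^W(v)$. ∎

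### Forks

A *fork* $f$ of colour $j$ at $x=uv\in F$ consists of two vertex-disjoint paths, called *arms*, starting at $u$ and $v$. Each arm alternates between $M_j$ and $F$, and begins and ends with an edge of $M_j$. We write $E(f)$ for the set of $F$-edges of the arms, and require $|E(f)|\le L-2$. The *tip* $\tau(f)$ is the pair of far ends of the arms.

The sets $x$, $V(E(f))$ and $\tau(f)$ partition the vertices of $f$. Forks at $x$ with tip in $F$ correspond exactly to short cycles through $x$ with one other free edge marked.

Let $W\subseteq F$ be a matching with $V(W)\cap x=\emptyset$. A fork $f$ at $x$ is *compatible* with $W$ if $W\cup E(f)$ is a matching and $\tau(f)\cap V(W)=\emptyset$. Its *weight* is then
$$w_W(f)=d^{-|E(f)\setminus W|}.$$

**Lemma 3.** *Suppose $|W|\le\ell^8$. Among the forks at $x$ compatible with $W$:*

1. *Those of any one colour have total weight at most $L^2$, and at most one of them has $E(f)\subseteq W$.*
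2. *Those containing a given vertex $a\notin x\cup V(W)$ have total weight $\tilde O(1)$.*
3. *Let $z$ be a pair of vertices disjoint from $x\cup V(W)$. Those that contain both vertices of $z$, and whose colour $j$ satisfies $M_j^W(x)\neq z$, have total weight $\tilde O(1/\Delta)$.*
4. *Those with $E(f)\cap W\ne\emptyset$ have total weight $\tilde O(1)$.*

*Proof.* A vertex of $f$ in $V(W)$ lies on an edge of $E(f)$, and this edge belongs to $W$ by compatibility. So the vertices outside $V(W)$ on the arm from $u$ are, in order,
$$u,\ a_0,\ b_1,a_1,\ \dots,\ b_k,a_k,$$
where $a_0=M_j^W(u)$, $a_{i-1}b_i\in F\setminus W$ and $a_i=M_j^W(b_i)$. The other arm has the same form.

Call the selection of $b_i$ a *step*, and say that it *produces* $b_i$ and $a_i$. Every vertex of $f$ outside $V(W)\cup x\cup M_j^W(x)$ is produced by a step.

Fix $j$. There are at most $L^2$ choices for the numbers $k,k'$ of steps in the two arms. The fork is then determined by its $k+k'<L$ steps and has weight $d^{-k-k'}$. A step has at most $d$ options, and at most two if it must produce a prescribed vertex. This proves part 1. It also gives two bounds for forks of colour $j$:

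- those in which a prescribed vertex is produced have total weight at most $2L^3/d=\tilde O(1/\Delta)$;
- those in which two prescribed vertices are produced by different steps have total weight at most $4L^4/d^2=\tilde O(1/\Delta^2)$.

For part 2, only $\tilde O(1)$ colours have $a\in M_j^W(x)$, by (3). Each contributes at most $L^2$. Every other colour contributes $\tilde O(1/\Delta)$.

For part 3, write $z=\{a,b\}$. By (3), only $\tilde O(1)$ colours have $M_j^W(x)\cap z\neq\emptyset$ or $M_j^W(a)=b$. Each contributes $\tilde O(1/\Delta)$, because $M_j^W(x)\ne z$ forces one of $a,b$ to be produced. For every other colour, $a$ and $b$ are produced by different steps, so the colour contributes $\tilde O(1/\Delta^2)$.

For part 4, fix $e\in W$. A fork with $e\in E(f)$ is compatible with $W-e$, and $w_W(f)=d\,w_{W-e}(f)$. Both ends of $e$ lie on the same arm, so $M_j^{W-e}(x)\ne e$. Apply part 3 to $W-e$ with $z=e$, and sum over $e$. ∎

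## 3. One random colour class

**Proposition 4.** *There is a random matching $N\subseteq F$ with the following properties.*

- *(a) No short cycle has all its free edges in $N$.*
- *(b) $\Pr[x\in N]\ge(1-\Delta^{-1/50})p$ for every $x\in F$.*
- *(c) $\Pr[S\subseteq N]\le2p^{|S|}$ for every $S\subseteq F$ with $|S|\le L$.*
- *(d) $N$ is a function of independent variables attached to the vertices and edges of $G$. Whether $x\in N$ depends only on the variables within distance $O(LT)$ of $x$.*

### 3.1 Parameters

For $0\le t\le T$ define
$$\rho_t=\frac{tp}{T},\qquad \alpha_t=1-(d+\Lambda)\rho_t,\qquad \beta_t=\prod_{i<t}\Big(1-\frac{4Rp}{T\alpha_i^2}\Big),\qquad\gamma_t=\alpha_t^2\beta_t,$$
$$\pi_t=\frac p{T\gamma_t},\qquad A_t=(d+\Lambda)\alpha_t\beta_t,\qquad B_t=4R\beta_t,\qquad D=\Delta^{9/10}.$$
An edge will be available at time $t$ with probability about $\gamma_t$. Each end contributes a factor $\alpha_t$, and the short cycles contribute $\beta_t$. The definitions give, for $t<T$,
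$$1-\pi_tA_t=\frac{\alpha_{t+1}}{\alpha_t},\qquad 1-\pi_tB_t=\frac{\beta_{t+1}}{\beta_t}.\tag{4}$$

We have $\alpha_t\ge\alpha_T=\Lambda p\ge1/\ell$, so both ratios in (4) are $1-o(1)$. Also
$$\sum_{t<T}\frac p{T\alpha_t^2}\le\frac1{d+\Lambda}\sum_{t<T}\Big(\frac1{\alpha_{t+1}}-\frac1{\alpha_t}\Big)=\frac1\Lambda .$$
Hence $\beta_t\ge e^{-8R/\Lambda}=\Delta^{-1/250}$. Consequently
$$\gamma_t\ge\Delta^{-1/200},\qquad \frac{\gamma_{t+1}}{\gamma_t}\ge\frac12,\qquad \Delta\pi_t\le\sigma:=\Delta^{-1/25}.\tag{5}$$

### 3.2 The process

We maintain a set $I_t$ of selected edges and a set $Y_t$ of available edges, starting with $I_0=\emptyset$ and $Y_0=F$. Round $t$, for $0\le t<T$, has three parts.

**Prune.** For a vertex $v$, let $\Gamma_t^*(v)$ be the set of edges of $Y_t$ at $v$. For $x\in Y_t$, let $\Gamma_t^*(x)$ be the set of edges of $Y_t$ that are tips of forks $f$ at $x$ with $E(f)\subseteq I_t$. Call $x\in Y_t$ *bad* if one of the following holds.

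- **(B1)** $|\Gamma_t^*(v)|>A_t$ for an end $v$ of $x$.
- **(B2)** $|\Gamma_t^*(x)|>B_t$.
- **(B3)** $|\Gamma_t^*(x)\cap\Gamma_t^*(y)|>D$ for some $y\in V(G)\cup Y_t$ other than $x$.

Let $X_t$ consist of the edges of $Y_t$ that are not bad. For $z\in V(G)\cup X_t$ put $\Gamma_t(z)=\Gamma_t^*(z)\cap X_t$. These sets have size at most $A_t$ for vertices and at most $B_t$ for edges. The sets belonging to distinct $z$ share at most $D$ elements.

**Sample.** Put each edge of $X_t$ into a set $P_t$ independently with probability $\pi_t$.

Let $\kappa(z)=\alpha_{t+1}/\alpha_t$ for a vertex $z$, and $\kappa(z)=\beta_{t+1}/\beta_t$ for $z\in X_t$. Toss an independent coin for each $z$, with heads probability
$$\kappa(z)(1-\pi_t)^{-|\Gamma_t(z)|}.$$
This is at most $1$ by (4) and Bernoulli's inequality. Call $z$ *spared* if its coin shows heads and $\Gamma_t(z)\cap P_t=\emptyset$. This happens with probability exactly $\kappa(z)$.

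**Update.** Call $x\in X_t$ *hit* if another edge of $P_t$ meets $x$, or if $x$ lies on a short cycle whose other free edges all belong to $I_t\cup P_t$. Set
$$I_{t+1}=I_t\cup\{x\in P_t: x\text{ is not hit}\},$$
$$Y_{t+1}=\{x\in X_t: x\text{ is not hit, and }x\text{ and both its ends are spared}\}.$$

Finally, let $N=I_T$.

By induction, $I_t$ is a matching and $V(I_t)\cap V(Y_t)=\emptyset$. Moreover, no short cycle has all its free edges in $I_t$, or in $I_t\cup\{x\}$ with $x\in Y_t$. This gives (a).

Realize all random choices by independent uniform variables attached to the vertices and edges, with fresh variables in each round. The outcome of a round at an edge depends only on the current state and on variables within distance $O(L)$. This gives (d).

### 3.3 Joint probabilities

A *pattern* is a pair $(W,S)$ of subsets of $F$. It *occurs at time $t$* if $W\subseteq I_t$ and $S\subseteq Y_t$. It is *consistent* if $W$ is a matching and $V(W)\cap V(S)=\emptyset$. Only consistent patterns can occur.

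**Lemma 5.** *If $|W|+|S|\le\ell^8$, then $(W,S)$ occurs at time $t$ with probability at most*
$$2^{t/T}\rho_t^{|W|}\alpha_t^{|V(S)|}\beta_t^{|S|}.$$

*Proof.* This is clear for $t=0$. Suppose a consistent pattern $(W,S)$ occurs at time $t+1$, and put $Z=V(S)\cup S$. Then for some $U\subseteq W$ both of the following hold:

- (i) $W\setminus U\subseteq I_t$ and $U\cup S\subseteq X_t$;
- (ii) $U\subseteq P_t$ and every $z\in Z$ is spared.

The set $U$ is a matching vertex-disjoint from $S$. So by induction, (i) has probability at most
$$2^{t/T}\rho_t^{|W\setminus U|}\gamma_t^{|U|}\alpha_t^{|V(S)|}\beta_t^{|S|}.$$

Condition on a history satisfying (i), and let $\Gamma=\bigcup_{z\in Z}\Gamma_t(z)$. Since $|Z|\le3\ell^8$, pruning ensures that
$$|\Gamma|\ge\sum_{z\in Z}|\Gamma_t(z)|-5\ell^{16}D.$$
If $U\cap\Gamma\ne\emptyset$, then (ii) is impossible. Otherwise, by independence, its probability is at most
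$$\pi_t^{|U|}(1-\pi_t)^{-5\ell^{16}D}\prod_{z\in Z}\kappa(z)\le 2^{1/T}\pi_t^{|U|}\prod_{z\in Z}\kappa(z).$$
Here we used $\pi_tD\le\Delta^{-1/10}$.

Multiply the two bounds and sum over $U$. Since $\rho_t+\gamma_t\pi_t=\rho_{t+1}$, the binomial theorem completes the induction. ∎

Taking $t=T$ and $S=\emptyset$ proves (c). Lemma 5 does not assume that pruning is rare, so we may use it to prove that pruning is rare.

Fix $t$, and take unions of patterns coordinatewise. The *cost* of a pattern $(W',S')$ relative to $(W,S)$ is
$$\rho_t^{|W'\setminus W|}\,\alpha_t^{|V(S')\setminus V(S)|}\,\beta_t^{|S'\setminus S|}$$
if their union is consistent, and is $0$ otherwise.

**Lemma 6.** *Consider a finite indexed family of patterns $(W_i,S_i)$ with $|W_i|\le2L$ and $|S_i|=1$. Suppose that, relative to every consistent union of fewer than $r$ members, the total cost of the family is at most $\mu>0$. Then the number $Z$ of members occurring at time $t$ satisfies $\Pr[Z>\lambda\mu]\le2\lambda^{-r}$ for all $\lambda>0$.*

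*Proof.* Expand $Z^r$ as a sum over ordered $r$-tuples of members. By Lemma 5, the union of a tuple occurs with probability at most twice the product of the costs of its members, each taken relative to the union of the preceding ones. Summing over the last index first gives $\mathbb E Z^r\le2\mu^r$. Apply Markov's inequality. ∎

### 3.4 Pruning is rare

**Lemma 7.** *For each $x\in F$ and $t<T$, the probability that $x$ is a bad edge of $Y_t$ is at most $1/\Delta$.*

*Proof.* We apply Lemma 6 to four kinds of families. In each case $(W,S)$ denotes a consistent union of fewer than $r$ members. We use $\rho_t\le1/d$ and $\alpha_t,\beta_t\le1$ throughout.

**(B1).** For an end $v$ of $x$, take the patterns $(\emptyset,\{e\})$ with $v\in e\in F$. If $e\notin S$, its other end lies outside $V(S)$, so its cost is at most $\alpha_t\beta_t$. The total cost is therefore at most
$$d\alpha_t\beta_t+r\le\mu:=(d+\Lambda/2)\alpha_t\beta_t.$$
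We have $A_t/\mu\ge1+\Lambda/(4d)\ge1+1/\ell$. Allowing for both ends, (B1) has probability at most $4(1+1/\ell)^{-r}$.

**(B2).** Take the patterns $(E(f),\{\tau(f)\})$, where $f$ is a fork at $x$ with $\tau(f)\in F$. Then $x$, $V(W)$ and $V(S)$ are pairwise disjoint. A fork of nonzero cost is compatible with $W$ and costs at most $w_W(f)$.

By parts 2 and 4 of Lemma 3, the forks with $\tau(f)\cap V(S)\neq\emptyset$ or $E(f)\cap W\ne\emptyset$ have total cost $\tilde O(1)$. Every other fork costs at most $\gamma_t\rho_t^{|E(f)|}$. By (P2), these other forks have total cost at most
$$\gamma_t\sum_{k\ge1}kRd^{k-1}\rho_t^{k-1}=\frac{R\alpha_t^2\beta_t}{(1-d\rho_t)^2}\le R\beta_t .$$
So we may take $\mu=2R\beta_t=B_t/2$, and (B2) has probability at most $2^{1-r}$.

**(B3), for a fixed vertex $y$.** If $y\in x$, the intersection is empty. Otherwise restrict the preceding family to the forks with $y\in\tau(f)$. Then $y\notin V(W)$, and part 2 of Lemma 3 bounds the total cost by $\tilde O(1)\le D/2$. The probability is at most $2^{1-r}$.

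**(B3), for a fixed edge $y\ne x$.** Consider pairs $(f,f')$ of forks at $x$ and $y$ respectively, with a common tip in $F$, such that no edge of $E(f)\cup E(f')$ meets $x\cup y$. Associate with such a pair the pattern
$$(E(f)\cup E(f'),\{\tau(f)\}).$$
If $x,y\in Y_t$, then at least $|\Gamma^*_t(x)\cap\Gamma^*_t(y)|$ members of this family occur.

Take a pair of nonzero cost, with colours $j,j'$, and put $W'=W\cup E(f)$. Then $f$ is compatible with $W$, and $f'$ is compatible with both $W$ and $W'$. The cost is at most $w_W(f)\,w_{W'}(f')$.

*Case 1: $E(f')\not\subseteq W'$.* Then $f'$ has a step relative to $W'$, so $M_{j'}^{W'}(y)\ne\tau(f')=\tau(f)$. For fixed $f$, part 3 of Lemma 3 with $z=\tau(f)$ bounds the sum of $w_{W'}(f')$ by $\tilde O(1/\Delta)$. By part 1, the sum of $w_W(f)$ is at most $2\Delta L^2$. This case contributes $\tilde O(1)$.

*Case 2: $E(f')\subseteq W'$.* Now $f'$ is determined by $f$ and $j'$, by part 1 of Lemma 3. Let $z=M_{j'}^W(y)$. Each vertex of $z$ lies in the common tip or on an edge of $E(f')\setminus W\subseteq E(f)$. Hence $f$ contains both vertices of $z$, and $z$ is disjoint from $x\cup V(W)$.

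For each $j'$, the forks $f$ with $M_j^W(x)\neq z$ have total weight $\tilde O(1/\Delta)$, by part 3 of Lemma 3. Summing over $j'$, they contribute $\tilde O(1)$.

It remains to consider the pairs $(j,j')$ with $M_j^W(x)=M_{j'}^W(y)$. Each contributes at most $L^2$. By (P3), at most $\Delta^{4/5}$ of them satisfy $M_j(x)=M_{j'}(y)$. In every other such pair, one of the two colours appears on an edge between $x\cup y$ and $V(W)$. There are $\tilde O(1)$ choices for that colour, and then $\tilde O(1)$ choices for the other by (3).

The total cost is thus $\tilde O(\Delta^{4/5})\le D/2$, and the probability is again at most $2^{1-r}$.

**Conclusion.** In (B3), only vertices and edges $y$ within distance $4L$ of $x$ matter. There are at most $\Delta^{5L}=e^{O(\ell^3)}$ of them. Since $r\ge\ell^4$, the total probability is at most
$$4(1+1/\ell)^{-r}+(1+\Delta^{5L})2^{1-r}\le1/\Delta.\qquad∎$$

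### 3.5 Proof of (b)

Condition on the history before round $t$, and suppose $x=uv\in X_t$. Let $H_k$ be the event that $x$ lies on a short cycle with exactly $k$ other free edges in $P_t$ and all remaining other free edges in $I_t$.

The event $H_0$ is impossible. For $k\ge1$, Lemma 2 with $W=I_t$ gives
$$\Pr[H_k]\le2\Delta d^{k-1}\pi_t^k\le2\sigma^k.$$
Another edge of $P_t$ meets $x$ with probability at most $2\sigma$. So $x$ is hit with probability at most $5\sigma$. Being hit is independent of whether $x\in P_t$. Therefore $x$ enters $I_{t+1}$ with probability at least $(1-5\sigma)\pi_t$.

The size of a union is at most the sum of the sizes, so $u,v,x$ are all spared with probability at least
$$\kappa(u)\kappa(v)\kappa(x)=\gamma_{t+1}/\gamma_t.$$
If they are all spared, no edge of $P_t$ meets $x$, and $H_1$ fails because it requires an edge of $\Gamma_t(x)\cap P_t$. Hence $x\in Y_{t+1}$ with probability at least
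$$\frac{\gamma_{t+1}}{\gamma_t}-4\sigma^2\ge(1-8\sigma^2)\frac{\gamma_{t+1}}{\gamma_t}.$$

Now remove the conditioning, and put $\phi_t=\Pr[x\in X_t]/\gamma_t$. By Lemma 7 and (5),
$$\phi_0\ge1-1/\Delta,\qquad\phi_{t+1}\ge(1-8\sigma^2)\phi_t-\Delta^{-199/200}.$$
Thus $\phi_t\ge1-O(\Delta^{-3/100})$ for all $t<T$. An edge is selected at most once, and $\pi_t\gamma_t=p/T$, so
$$\Pr[x\in N]\ge\sum_{t<T}(1-5\sigma)\pi_t\gamma_t\phi_t\ge(1-\Delta^{-1/50})p .$$
This completes the proof of Proposition 4. ∎

## 4. Adding a batch of colours

**Proposition 8.** *Assume (1), and let $\theta=(1-1/\ell)mp$. We can append $m$ matchings to obtain a $(d',R',c')$-bounded partial colouring, where*
$$d'=(1-\theta)d,\qquad R'=(1-\theta)R+m,\qquad c'=c+4\Delta^{1/4}.$$

*Proof.* Note that $\theta=\tilde O(\Delta^{-1/2})$. Let $N_1,\dots,N_m$ be independent copies of $N$. Put
$$\mathcal M_i=\{M_1,\dots,M_q,N_1,\dots,N_{i-1}\},$$
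so that $|\mathcal M_i|\le3\Delta$. At index $i$, "the past" means $N_1,\dots,N_{i-1}$.

**Cleaning.** Obtain $N_i'$ from $N_i$ by deleting each edge $x$ for which either:

- for some $M\in\mathcal M_i$, $x$ is the first edge of a path with $2L-1$ edges lying alternately in $N_i$ and $M$; or
- for some $j<i$, $x$ lies on a cycle of length at most $2L$ in $N_i\cup N_j$.

Fix $x\in F$ and condition on the past. By Proposition 4(c) and (2), a deletion of $x$ of the first kind has probability at most
$$3\Delta\cdot2d^{L-1}\cdot2p^L=12\Delta p\,(pd)^{L-1}\le p/\Delta.$$
By Lemma 2 with $W=\emptyset$, a deletion of the second kind has probability at most
$$m\sum_{k=1}^{L-1}2d^{k-1}p^{k+1}\le2mLp^2=\tilde O(\Delta^{-1/2})\,p.$$
Therefore
$$\Pr[x\in N_i'\mid\text{past}]\ge(1-2\Delta^{-1/50})p.\tag{6}$$

Set $M_{q+i}=N_i'\setminus\bigcup_{j<i}N_j'$. This always gives a partial colouring. Indeed, consider a cycle formed by $M_{q+i}$ and an earlier class. The first deletion rule excludes it if its length exceeds $2L$. Otherwise it is excluded by Proposition 4(a) or by the second rule.

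**Claim.** *Let $1\le k<L$ and $n>0$. Let $\mathcal Q$ be a family of at most $n$ sets of $k$ edges of $F$, with repetitions allowed, such that each edge lies in $\tilde O(n/\Delta)$ members. With probability at least $1-\exp(-\Delta^{1/4})$, at most $(1-k\theta)n$ members remain entirely uncoloured.*

*Proof of the claim.* Let $\mathcal Q_i$ consist of the members containing no edge of $N_1'\cup\dots\cup N_i'$. If $|\mathcal Q_{i-1}|>(1-k\theta)n$, put $\xi_i=|\mathcal Q_{i-1}|-|\mathcal Q_i|$. Otherwise put $\xi_i=kpn$.

By (6), Proposition 4(c) and inclusion–exclusion, a given member contains an edge of $N_i'$ with conditional probability at least $(1-2\Delta^{-1/50})kp-k^2p^2$. Hence
$$\mathbb E[\xi_i\mid\text{past}]\ge kpn-\eta,\qquad\text{where }\eta=\frac{kpn}{2\ell}.$$

Let $g(e)$ be the number of members of $\mathcal Q$ containing $e$, so $\sum_e g(e)\le kn$. Proposition 4(c) gives
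$$\mathbb E\Big(\sum_{e\in N_i}g(e)\Big)^2\le2p\sum_eg(e)^2+2p^2\Big(\sum_eg(e)\Big)^2=\tilde O(p^2n^2).$$
So $\mathbb E[\xi_i^2\mid\text{past}]\le\nu$ for some fixed $\nu=\tilde O(p^2n^2)$.

Since $e^{-s}\le1-s+s^2/2$ for $s\ge0$, we obtain, for $\lambda>0$,
$$\mathbb E\,e^{-\lambda\sum_i\xi_i}\le\exp\big(-\lambda m(kpn-\eta)+m\lambda^2\nu/2\big).$$
If the conclusion of the claim fails, then
$$\sum_i\xi_i=|\mathcal Q|-|\mathcal Q_m|<k\theta n=m(kpn-2\eta).$$
Markov's inequality with $\lambda=\eta/\nu$ bounds the probability of this by $\exp(-m\eta^2/(2\nu))\le\exp(-\Delta^{1/4})$. The claim follows.

**Preserving (P1).** For each vertex, apply the claim to its edges in $F$, with $k=1$ and $n=d$. Each edge lies in at most $1\le\ell^2n/\Delta$ members. The conclusion is (P1) for $d'$.

**Preserving (P2).** Fix $x\in F$ and $1\le k<L$. For each cycle counted in (P2), take its set of $k$ free edges other than $x$. Let $n=Rd^{k-1}\ge d^k$.

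A member containing an edge $y$ corresponds to a fork at $x$ with tip $y$ and $|E(f)|=k-1$. By part 2 of Lemma 3 with $W=\emptyset$, there are $\tilde O(d^{k-1})=\tilde O(n/\Delta)$ such members. So the claim applies.

When its conclusion holds, at most $(1-k\theta)n\le(1-\theta)^kRd^{k-1}$ of these cycles remain. Given (P1) for $d'$, Lemma 2 shows that the new colours create at most $m(d')^{k-1}$ more. The sum is $R'(d')^{k-1}$, as required.

**Preserving (P3).** For distinct $x,y\in F$, let $J(x,y)$ be the set of indices $i$ such that $x\notin N_i$ and $N_i(x)=M(y)$ for some $M\in\mathcal M_i$.

Given the past, there are at most $3\Delta$ pairs $M(y)$. Each requires $N_i$ to contain one of at most two specified pairs of distinct edges. Thus $i\in J(x,y)$ has conditional probability at most $12\Delta p^2$, and
$$\Pr\big[|J(x,y)|>\Delta^{1/4}\big]\le(12m\Delta p^2)^{\Delta^{1/4}}\le\exp(-\Delta^{1/4}).$$
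The set $J(x,y)$ is empty unless $x$ and $y$ are within distance two.

Suppose $x,y$ remain uncoloured and $M_i(x)=M_j(y)$ with $\max(i,j)>q$. Then $i\ne j$, since $x\neq y$. If $i>j$, then $i-q\in J(x,y)$, and by (3) there are at most two possible $j$ for each $i$. The case $j>i$ is symmetric. So the count in (P3) grows by at most $2|J(x,y)|+2|J(y,x)|$. This is at most $4\Delta^{1/4}$ if both sets have size at most $\Delta^{1/4}$.

**The Local Lemma.** Each failure event above has probability at most $\exp(-\Delta^{1/4})$. Attach it to its vertex, or to an end of its edge $x$. Each vertex receives $\Delta^{O(1)}$ events. By Proposition 4(d), each event is determined by variables within distance $O(LT)$ of its vertex. It therefore shares variables with at most
$$\Delta^{O(LT)}=\exp\big(\tilde O(\Delta^{1/20})\big)$$
others. By the Local Lemma, all failures can be avoided simultaneously. ∎

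## 5. Proof of Theorem 1

### Colouring almost all edges

Let $d_0=R_0=\Delta$. As long as $d_i\ge\Delta/\ell^2$, define
$$\theta_i=\frac{(1-1/\ell)m}{d_i+4000R_i/\ell},\qquad d_{i+1}=(1-\theta_i)d_i,\qquad R_{i+1}=(1-\theta_i)R_i+m.$$
Note that $\theta_i=o(1)$. We claim that
$$1\le R_i/d_i\le1+3\ln(\Delta/d_i).\tag{7}$$
This holds for $i=0$. If it holds for $i$ and $d_i\ge\Delta/\ell^2$, then $R_i\le d_i\sqrt\ell$, and so $\theta_i\ge(1-1/\ell)m/(2d_i)$. Hence
$$0\le\frac{R_{i+1}}{d_{i+1}}-\frac{R_i}{d_i}=\frac m{d_{i+1}}\le3\theta_i\le3\ln\frac{d_i}{d_{i+1}},$$
which proves (7) for $i+1$.

The lower bound on $\theta_i$ also shows that there is a first index $h$ with $d_h<\Delta/\ell^2$. For $i<h$,
$$(1-1/\ell)m=(d_i-d_{i+1})\Big(1+\frac{4000}\ell\cdot\frac{R_i}{d_i}\Big).$$
Sum over $i$ and use (7). Since $1+3\ln(\Delta/s)$ decreases in $s$,
$$(1-1/\ell)mh\le\Delta+\frac{4000}\ell\int_0^\Delta\Big(1+3\ln\frac\Delta s\Big)\,ds=\Delta+\frac{16000\Delta}\ell.\tag{8}$$
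In particular, $mh\le2\Delta$ and $4h\Delta^{1/4}\le8\Delta^{3/4}\le\Delta^{4/5}$.

The empty partial colouring is $(\Delta,\Delta,0)$-bounded. The estimates above verify (1) at each index $i<h$, so we may apply Proposition 8 $h$ times. We obtain a partial colouring with $q=mh$ colours that satisfies (P1) and (P2) with
$$d=d_h<\Delta/\ell^2,\qquad R=R_h=o(\Delta/\ell).$$

### Colouring the remaining edges

Give each edge of $F$, independently and uniformly, one of $n=\lceil10\Delta/\ell\rceil$ new colours. Consider three types of bad event.

1. Two edges get the same colour, and they are adjacent or are the free edges of an $M_j$-cycle of length four.
2. The $k\ge3$ free edges of an $M_j$-cycle all get the same colour.
3. On a cycle of $F$ of length $2k\ge4$, the odd-numbered edges all get one colour and the even-numbered edges all get one colour.

There is no upper limit on the cycle lengths here. If no bad event occurs, the resulting colouring of $G$ is proper and acyclic.

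The three types have probabilities $n^{-1}$, $n^{1-k}$ and $n^{2-2k}$. By (P1), (P2) and Lemma 2, a given edge is involved in at most $2d+R$, $2\Delta d^{k-2}$ and $d^{2k-2}$ such events respectively.

For an event $B$ involving $s$ edges of $F$, let $w_B=2^s\Pr[B]$. The sum of $w_B$ over the events involving a given edge is at most
$$\frac{4(2d+R)}n+\sum_{k\ge3}2\Delta d^{k-2}\,2^kn^{1-k}+\sum_{k\ge2}4^k\Big(\frac dn\Big)^{2k-2}\le\frac{32\Delta d}{n^2}+o(1)<\frac12 .$$
Hence $\prod_{B'\sim B}(1-w_{B'})\ge2^{-s}$, and the Local Lemma gives a colouring with no bad event. By (8),
$$a'(G)\le mh+n\le\Delta+\frac{17000\,\Delta}{\ln\Delta}.\qquad∎$$

## References

1. N. Alon, C. McDiarmid, B. Reed, Acyclic coloring of graphs, *Random Structures Algorithms* 2 (1991), 277–288.
2. N. Alon, B. Sudakov, A. Zaks, Acyclic edge colorings of graphs, *J. Graph Theory* 37 (2001), 157–167.
3. A. Bernshteyn, New bounds for the acyclic chromatic index, arXiv:1412.6237.
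4. X. S. Cai, G. Perarnau, B. Reed, A. B. Watts, Acyclic edge colourings of graphs with large girth, arXiv:1411.3047.
5. M. Delcourt, L. Postle, Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings, arXiv:2204.08981.
6. L. Esperet, A. Parreau, Acyclic edge-coloring using entropy compression, *European J. Combin.* 34 (2013), 1019–1027.
7. P. M. S. Fialho, B. N. B. de Lima, A. Procacci, A new bound on the acyclic edge chromatic number, *Discrete Math.* 343 (2020), 112037.
8. J. Fiamčík, The acyclic chromatic class of a graph, *Math. Slovaca* 28 (1978), 139–145.
9. I. Giotis, L. Kirousis, K. I. Psaromiligkos, D. M. Thilikos, Acyclic edge coloring through the Lovász Local Lemma, *Theoret. Comput. Sci.* 665 (2017), 40–50.
10. S. Glock, F. Joos, J. Kim, M. Kühn, L. Lichev, Conflict-free hypergraph matchings, *J. London Math. Soc.* 109 (2024).
11. F. Iliopoulos, Improved bounds for coloring locally sparse hypergraphs, arXiv preprint, April 2020.
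12. S. Janson, K. Oleszkiewicz, A. Ruciński, Upper tails for subgraph counts in random graphs, *Israel J. Math.* 142 (2004), 61–92.
13. L. Kirousis, J. Livieratos, A. Singh, An improvement on the bound for the acyclic chromatic index, arXiv:2602.14859.
14. M. Molloy, B. Reed, Further algorithmic aspects of the local lemma, *Proc. 30th STOC* (1998), 524–529.
15. M. Molloy, B. Reed, *Graph Colouring and the Probabilistic Method*, Springer, 2002.
16. S. Ndreca, A. Procacci, B. Scoppola, Improved bounds on coloring of graphs, arXiv:1005.1875.
17. N. Pippenger, J. Spencer, Asymptotic behavior of the chromatic index for hypergraphs, *J. Combin. Theory Ser. A* 51 (1989), 24–42.
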